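\documentclass[12pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem \ref{aa}}
\newtheorem*{thmb}{Theorem \ref{bb}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\FF}{\mathbf F}
\newcommand{\HH}{\mathfrak H}
\newcommand{\sym}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\MM}{\overline{\mathcal M}}
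\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\R}{\mathrm R}
\newcommand{\db}{\bar\partial}
\newcommand{\se}{\mathsf e}
\newcommand{\fb}{\mathsf f}

\title[The exact range of the Gorenstein conjecture]{The exact range of the Gorenstein conjecture for $\MM_{g,n}$ in genus at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $g\leq 5$ or $n\geq 10$. We prove that the tautological Chow ring $R^\bullet(\MM_{g,n})$ is Gorenstein if and only if $g\leq 1$ or $g+n\leq 15$. In genus two the first failure is thus at $n=14$, six points earlier than in cohomology. The positive cases come from a decomposition of the diagonal that applies even when the full Chow ring is infinite dimensional. The negative cases come from a height pairing, whose nonvanishing is reduced to that of $L'(f,9)$ for the cusp form $f$ of weight $18$.
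\end{abstract}

\maketitle

\section{Introduction}

The tautological ring $R^\bullet(\MM_{g,n})$ is the subalgebra of the rational Chow ring spanned by boundary strata decorated with $\psi$- and $\kappa$-classes. Its image in cohomology is written $RH^\bullet(\MM_{g,n})$. Either ring is called \emph{Gorenstein} if the intersection pairing on it is perfect. The Gorenstein conjecture, modelled on Faber's conjectures for $\M_g$, predicted that this is always so. It is true in genus zero and one \cite{keel,genusone}.

The first counterexample is due to Petersen and Tommasi \cite{pt}, who showed that $RH^\bullet(\MM_{2,N})$ is not Gorenstein for some $N\in\{8,12,16,20\}$. The same then follows for $R^\bullet$, because a Gorenstein ring $R^\bullet$ maps isomorphically onto $RH^\bullet$. Petersen \cite{compacttype} later proved that $N=20$. Canning \cite{canning} extended the failure of both rings to all $g\geq2$ with $2g+n\geq 24$, and conjectured that both are Gorenstein for the other $110$ pairs with $g\geq 2$. In Chow, he records this for the $35$ pairs with $g=2$ and $n\leq 9$, or $g\geq3$ and $2g+n\leq14$, where the whole Chow ring is tautological \cite{ckgp}. For the analogous conjectures on curves of compact type and on smooth curves, see \cite{cls,pixton}.

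A recent paper of Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{six} suggests that the Chow ring behaves differently. They exhibit a homologically trivial combination of strata on $\MM_{2,14}$, and show that it is nonzero in Chow if a conjecture of Harder \cite{harder} holds. (They also report proposed $p$-adic proofs of the nonvanishing, which they have not verified.) Granting the nonvanishing, they deduce that $R^\bullet\to RH^\bullet$ has a kernel whenever $g\geq2$ and $g+n\geq16$. They ask what happens when $g+n<16$.

In this paper we locate the threshold. If $g\leq5$ or $n\geq10$, we prove that
\[ R^\bullet(\MM_{g,n})\text{ is Gorenstein}\quad\Longleftrightarrow\quad g\leq1\ \text{ or }\ g+n\leq15. \]
For $g\leq5$ the same condition is equivalent to the injectivity of $R^\bullet\to RH^\bullet$. We also obtain some cases in genus $6$, $7$ and $8$. Altogether, of the $75$ pairs left open in Chow in \cite{canning}, we show that $26$ are Gorenstein and that $21$ are not. In particular, Canning's conjecture is false in Chow. We do not reach a classification in every genus: $28$ pairs remain, and they are listed in Remark \ref{left}.

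The positive cases cannot be obtained by showing that all classes are tautological, since this is false already on $\MM_{2,10}$. We show instead that a class in the kernel of the pairing vanishes as soon as its restrictions to certain boundary strata vanish and the Chow groups of the \emph{complement} of these strata come from fewer marked points. The nontautological cycles on the strata then play no role. The complement has to include singular curves, since $\MM_{2,14}$ occurs in the boundary of $\MM_{3,12}$, $\MM_{4,11}$ and $\MM_{5,10}$. For the negative cases we follow Harder's idea that an Eisenstein series should produce a height proportional to a central derivative.

\subsection{Conventions} Chow groups and cohomology have rational coefficients, and stacks are over $\CC$, unless we say otherwise. Smooth Deligne--Mumford stacks are treated as orbifolds when we use Hodge theory. We write $\V$ for the standard local system on $\A_2$, and $\V_{l,m}$ for the irreducible one of highest weight $(l,m)$, which has Hodge weight $l+m$. Similarly $\V_k$ is the $k$th symmetric power of the standard local system on $\A_1$.

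\section{The main theorems and the plan of the proof}\label{outline}

Let $N_{g,n}\subset R^\bullet(\MM_{g,n})$ be the kernel of the intersection pairing. It is an $\sym_n$-stable ideal, and the forgetful maps $\pi_i$ push it forward into $N_{g,n-1}$. For a stable graph $\Gamma$, let $\xi_\Gamma\colon\prod_v\MM_{g_v,n_v}\to\MM_{g,n}$ be the gluing map. The next lemma is essentially in \cite{faberremark}.

\begin{lem}\label{boundary}
If $\alpha\in N_{g,n}$, then $\xi_\Gamma^*\alpha$ is the image of an $\Aut\Gamma$-invariant element of $\sum_v N_{g_v,n_v}\otimes\bigotimes_{w\neq v}R^\bullet(\MM_{g_w,n_w})$.
\end{lem}

\begin{proof}
By \cite[Appendix A]{gp}, $\xi_\Gamma^*\alpha$ lifts to $\bigotimes_vR^\bullet(\MM_{g_v,n_v})$. Average the lift over $\Aut\Gamma$. By the projection formula it lies in the kernel of the tensor product of the pairings, and this kernel is the stated sum.
\end{proof}

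Call a Chow class on an open subset of $\MM_{g,n}$ \emph{old} if it is a linear combination of restrictions of classes $\gamma$ and $\gamma\cdot\pi_i^*x$, where $\gamma$ is tautological and $x\in A^\bullet(\MM_{g,n-1})$ is arbitrary. When $n=0$, old means tautological. Our criterion rests on the argument of Bloch and Srinivas \cite{bs}; compare \cite{vial}.

\begin{prop}\label{criterion}
Let $G\subset\sym_n$ be a subgroup, let $U\subset\MM_{g,n}$ be open and $G$-stable, and let $\alpha\in N_{g,n}^G$. Assume that
\begin{enumerate}[\rm(i)]
\item the complement of $U$ is covered by gluing maps $\xi$ with $\xi^*\alpha=0$;
\item $n=0$ or $N_{g,n-1}=0$;
\item every class in $A^\bullet(U)^G$ is old.
\end{enumerate}
Then $\alpha=0$.
\end{prop}

\begin{proof}
Put $X=\MM_{g,n}$, and let $\gamma$ run through a basis of $R^\bullet(X)$. Let $P$ be the disjoint union of the sources of the maps $\xi$, a point for each $\gamma$, and a copy of $\MM_{g,n-1}$ for each pair $(\gamma,i)$. The operations $\xi_*$, $1\mapsto\gamma$ and $x\mapsto\gamma\cdot\pi_i^*x$ form a correspondence $\Theta$ from $P$ to $X$, defined over $\Q$. By (i) and (ii), its transpose $\Theta^t$ kills $\alpha$. Let $e$ be the averaging projector of $G$. By (iii) and excision,
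\[ e\,A_\bullet(X_L)\subset\Theta\,A_\bullet(P_L) \]
for $L=\CC$.

The inclusion then holds for every finitely generated field $L\supset\Q$. Indeed, embed $L$ in $\CC$. For $x\in A_\bullet(X_L)$, a relation $ex=\Theta y$ spreads out over a smooth $L$-variety, and we may specialize it to a closed point and take the norm.

Now let $T$ be a $\Q$-variety. Applying the inclusion at the generic points of $T$, taking closures and using noetherian induction, we get
\[ (e\times1)A_\bullet(X\times T)\subset(\Theta\times1)A_\bullet(P\times T). \]
Take for $T$ the coarse space of $X$ and apply this to the diagonal. We obtain a correspondence $\Xi$ with $e=\Theta\circ\Xi$. As $e=e^t$, it follows that $\alpha=e\alpha=\Xi^t\Theta^t\alpha=0$.
\end{proof}

We apply the criterion to the following open sets. Let $U_{2,n}=\M_{2,n}$. For $g=3,4$, let $U_{g,n}$ be the locus of irreducible curves. Let $U_{5,n}$ consist of the irreducible curves and the curves $C_0\cup L$, where $C_0$ is irreducible of arithmetic genus three and carries all markings, and $L\cong\PP^1$ meets $C_0$ in three points. Section \ref{old} is devoted to the following result.

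\begin{thma}
Let $2\leq g\leq5$ and $g+n\leq15$. If $n\neq12$, every class on $U_{g,n}$ is old. If $n=12$, every class fixed by two disjoint transpositions is old. Moreover, every $\sym_3$-invariant class on $\M_{2,14}$ is old.
\end{thma}

\begin{cor}\label{positive}
The ring $R^\bullet(\MM_{g,n})$ is Gorenstein if $g\leq5$ and $g+n\leq15$. It is also Gorenstein if $g=6$ and $n\leq5$, if $g=7$ and $n\leq3$, and if $(g,n)=(8,0)$.
\end{cor}

\begin{proof}
We use induction on $3g-3+n$, the cases $g\leq1$ being known. By \cite[Theorem 5]{fp}, the partitions indexing the irreducible constituents of the $\sym_n$-module $R^\bullet(\MM_{g,n})$ have at most $(2g-1+n)/2$ parts. For $n=12$ and $g\leq3$ they therefore dominate $(2,2,1^8)$. So if $N_{g,12}\neq0$, it contains a nonzero vector fixed by two disjoint transpositions. In view of Theorem \ref{aa}, for $g\leq5$ it only remains to check hypothesis (i) of Proposition \ref{criterion} for $\alpha\in N_{g,n}$.

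For $g=2$ this follows from Lemma \ref{boundary} and induction. It follows in the same way for $n=14$, and so
\begin{equation}\label{s3} N_{2,m}^{\sym_3}=0\qquad\text{for }3\leq m\leq14. \end{equation}

Let $3\leq g\leq5$ and let $C$ be a reducible curve. If all its components have geometric genus at most one, then $\xi_\Gamma^*\alpha=0$ for the dual graph $\Gamma$ of $C$. Otherwise choose a component $C_0$ of arithmetic genus $g_0\geq2$, and let $C_1,\dots,C_r$ be the connected components of the rest of the curve. Suppose that $C_j$ has genus $h_j$, carries $m_j$ markings and meets $C_0$ in $k_j$ points. Then $C$ lies in the image of
\[ \MM_{h_j,\,m_j+k_j}\times\MM_{g-h_j-k_j+1,\,n-m_j+k_j}. \]
If $h_j+m_j\geq1$, genus and number of points add up to at most $g+n$ in both factors. So both factors are Gorenstein, and $\alpha$ pulls back to zero.

We may thus assume that all $h_j=m_j=0$. Then $k_j\geq3$ and $g=g_0+\sum(k_j-1)$, so $r=1$ and $(g_0,k_1)$ is $(2,3)$, $(2,4)$ or $(3,3)$. In the last case $C\in U_{5,n}$. In the first two cases $n+k_1\leq14$ and $\sym_{k_1}$ acts trivially on $R^\bullet(\MM_{0,k_1})$, so the pullback of $\alpha$ vanishes by Lemma \ref{boundary} and \eqref{s3}.

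For the listed pairs with $g\geq6$, take $U=\M_{g,n}$. Its Chow ring is tautological by \cite{ckgp} for $g=6$, by \cite{clp} for $g=7$ and by \cite{789} for $g=8$. The factors of every boundary divisor are covered by the induction.
\end{proof}

That the bound $15$ cannot be raised is proved in Sections \ref{eisenstein} and \ref{height}. Let $\sym_2\wr\sym_7\subset\sym_{14}$ be the group preserving the partition into the pairs $\{2k-1,2k\}$.

\begin{thmb}
There is a nonzero, homologically trivial, $\sym_2\wr\sym_7$-invariant class $Q\in R^9(\MM_{2,14})$.
\end{thmb}

The range in the next corollary is the one obtained conditionally in \cite{six}. Since we do not identify $Q$ with the explicit class of that paper, we include the argument.

\begin{cor}\label{negative}
If $2\leq g\leq16$ and $g+n\geq16$, then $R^\bullet(\MM_{g,n})\to RH^\bullet(\MM_{g,n})$ is not injective.
\end{cor}

\begin{proof}
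Pullback along forgetful maps is injective, so let $g+n=16$. Write $g-2=2b+t$ with $t\in\{0,1\}$. Start from a vertex of type $(2,14)$. Attach a vertex of type $(1,2)$ to each of its first $b$ pairs of legs and, if $t=1$, a vertex of type $(1,1)$ to one further leg. The resulting graph $\Gamma$ has type $(g,n)$, and $\Aut\Gamma=\sym_2\wr\sym_b$ fixes $Q$. The class $\beta=\xi_{\Gamma*}(Q\otimes1)$ is tautological and homologically trivial.

By \cite[Appendix A]{gp}, $\xi_\Gamma^*\beta$ is a sum over graphs $\Gamma'$ with two contractions onto $\Gamma$, such that no edge is contracted by both. By Lemma \ref{boundary} and Corollary \ref{positive}, $Q$ vanishes on all boundary strata. So in a nonzero term, one contraction has a single vertex of type $(2,14)$ above the central vertex. The other contraction must send this vertex to the central one as well, because of its genus, and nothing else can be contracted to it. Every edge of $\Gamma$ meets the central vertex, so $\Gamma'=\Gamma$. Thus
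\[ \xi_\Gamma^*\beta=|\Aut\Gamma|\,(Q\otimes1)\prod_{\text{edges}}(-\psi-\psi'). \]
The number of edges equals the total dimension of the genus one factors, and $\int_{\MM_{1,1}}\psi_1=\int_{\MM_{1,2}}\psi_1\psi_2=1/24$. Hence the pushforward of $\xi_\Gamma^*\beta$ to $\MM_{2,14}$ is $\pm24^{-b-t}|\Aut\Gamma|\,Q\neq0$.
\end{proof}

A homologically trivial tautological class lies in $N_{g,n}$. Combining the two corollaries, and using \cite[Theorem 2]{canning} for $g>16$, we arrive at our main result.

\begin{thm}\label{main}
The ring $R^\bullet(\MM_{g,n})$ is not Gorenstein if $g\geq2$ and $g+n\geq16$. If $g\leq5$ or $n\geq10$, it is Gorenstein in all other cases. For $g\leq5$, it is Gorenstein exactly when it injects into cohomology.
\end{thm}

\begin{rem}\label{left}
We expect that for $g\geq2$ the ring is Gorenstein if and only if $g+n\leq15$ and $2g+n\leq23$. Both conditions are necessary, by Theorem \ref{main} and \cite{canning}. We have not proved sufficiency for the following pairs.
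\[
\begin{array}{c|cccccc}
g&6&7&8&9&10&11\\\hline
n&6\text{--}9&4\text{--}8&1\text{--}7&0\text{--}5&0\text{--}3&0\text{--}1
\end{array}
\]
\end{rem}

\section{Old classes in genus two to five}\label{old}

The method of this section, which is to study the conditions imposed by the marked points on a linear system, is that of Canning and Larson \cite{ckgp}. For smooth curves of genus five, the configurations of $8$, $9$ and $10$ points imposing dependent conditions are treated in \cite{liu,m510}. We need singular curves as well, and more points in genus two and three.

\subsection{Discarding closed loci}
By \cite[Theorem 1.4]{ckgp}, the Chow ring of $\MM_{g,m}$ is tautological for $g\leq5$ and $m\leq4$. So we assume that $n\geq5$, and we note that classes pulled back from at most four points are tautological. Write $\mathbb E$ for the Hodge bundle, $L_i$ for the cotangent lines, and $D=p_1+\dots+p_n$.

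We shrink $U_{g,n}$ in steps. By excision, a closed substack $W$ of the current open set may be discarded once the image of $A_\bullet(W)$ is known to be old. The same applies to invariants of a finite group. We use two sufficient conditions.
\begin{enumerate}[(a)]
\item $W$ is the preimage of a substack $B\subset U_{g,0}$, and $A_\bullet(W)$ is spanned by products of a tautological class and a class pulled back from the preimage of $B$ in $U_{g,2}$.
\item $[W]$ is tautological, and the classes on $W$ are restrictions of old classes.
\end{enumerate}
In (b), $W$ will usually be the degeneracy locus, of the expected codimension, of a map that evaluates pluricanonical forms (with prescribed poles) at marked points. Its components will be permuted transitively by symmetries of this map. Then $[W]$ is tautological by the formulas of Porteous and Grothendieck--Riemann--Roch.

\begin{lem}\label{surface}
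Let $\Sigma$ be $\PP^2$ or a Hirzebruch surface, and let $C\subset\Sigma$ be a reduced curve.
\begin{enumerate}[\rm(i)]
\item Distinct smooth points $p_1,\dots,p_n$ of $C$ impose independent conditions on $|C|$ if $K_\Sigma|_C+D$ has no nonzero section.
\item Let a connected linear algebraic group $G$ act on $\Sigma$, and let $B\subset[\,|C|/G\,]$ be open. Consider the stack of curves in $B$ with $n$ points imposing independent conditions. Its Chow ring is generated over $A^\bullet(B)$ by the pullbacks along the $p_i$ of equivariant lifts of a basis of $\mathrm{Pic}(\Sigma)_\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), Serre duality gives $H^1(\mathcal O_C(C-D))=0$, and sections of $\mathcal O_C(C)$ lift to $\Sigma$ since $H^1(\mathcal O_\Sigma)=0$. The stack in (ii) is open in a projective bundle over an open subset of $[\Sigma^n/G]$, and the hyperplane class of this bundle comes from $B$. Finally $[\Sigma^n/G]\to BG$ is a tower of Severi--Brauer bundles, to which the projective bundle formula applies rationally.
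\end{proof}

We also use \cite[Theorem 1.1]{hyper}: for $n\leq2g+6$, the Chow ring of the locus of irreducible hyperelliptic curves in $\MM_{g,n}$ is generated by tautological divisors. This settles $g=2$ for $n\leq10$. For $g\geq3$ it allows us to discard the hyperelliptic locus, by (a).

\subsection{Genus two}
Let $\C^n\supset\M_{2,n}$ be the fibered power of the universal curve over $\M_2$, and let $\iota_i$ be the hyperelliptic involution of the $i$th factor. For any class $x$, the class $(1+\iota_i)x$ is pulled back from a $\PP^1$-bundle over $\C^{n-1}$ with hyperplane class $\psi_i$, so it is old. The product $\iota_1\cdots\iota_n$ is isomorphic to the identity of the stack. For odd $n$ we get
\[ 2x=\sum_{i=1}^n(-1)^{i-1}(1+\iota_i)\,\iota_1\cdots\iota_{i-1}x, \]
so all classes are old. This covers $n=11$ and $n=13$.

Next put $b_{ij}=\Delta_{ij}-\frac12(\psi_i+\psi_j)$, where $\Delta_{ij}$ is a diagonal and $\psi_i$ is the relative canonical class of the $i$th factor. By Tavakol \cite{tavakol}, we have $\sum b_{ij}b_{kl}b_{rs}=0$ in $A^3(\C^6)$, the sum being over the $15$ perfect matchings. View this as a relative self-correspondence of $\C^3$, and apply it to a class $x$ on $\C^n$ that is symmetric in three factors. The correspondence $b$ on one factor differs from the identity by operators with old image. So each of the six matchings that join source to target gives $x$, modulo old classes. Each of the other nine gives a class $b_{ij}\cdot\pi_i^*x'$. Hence $x$ is old. This proves the assertion for $n=14$.

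Finally let $n=12$, with the transpositions $(1\,2)$ and $(11\,12)$. The divisor $p_i+p_j\sim K$ maps isomorphically onto an open subset of $\M_{2,11}$, so we discard all these divisors by (b). Let $W$ be the locus
\[ p_3+\dots+p_{12}\sim3K+2p_1+2p_2. \]
A noncanonical line bundle of degree two has a unique effective divisor. Therefore $W/(11\,12)$ maps isomorphically onto an open subset of $\M_{2,10}$, and invariant classes on $W$ are restrictions of pullbacks. The locus $W$ has codimension two. It is the degeneracy locus of the evaluation of the $11$-dimensional space $H^0(4K+2p_1+2p_2)$ at $p_3,\dots,p_{12}$, so we discard it by (b).

The system $|K+p_1+p_2|$ maps $C$ to a plane quartic with one node. It embeds $C$ in the blowup $\Sigma$ of the node, where $C$ meets the exceptional curve in $p_1+p_2$. We have $-K_\Sigma|_C=3K+2p_1+2p_2$. So on the complement of $W$, modulo $(1\,2)$, Lemma \ref{surface} applies to the ten points $p_3,\dots,p_{12}$. These avoid the exceptional curve, and the hyperplane class at $p_i$ equals $\psi_i$ modulo classes from $\M_{2,2}$. Thus all invariant classes on the complement are tautological.

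\subsection{Canonical curves on surfaces}
From now on $g\geq3$ and $C$ is not hyperelliptic. Then $\omega_C$ is very ample, also for the $3$-connected curves $C_0\cup L$ \cite[Theorem 3.6]{cfhr}. In genus three, $C$ is a plane quartic. In genus four, it is a cubic section of a unique irreducible quadric.

In genus five, put $C_0=C$ if $C$ is irreducible. Then $C_0$ spans $\PP^4$ and has degree at least $7$. There are three independent quadrics $q_1,q_2,q_3$ through $C$, and they are irreducible. If the quartic surface $q_1\cap q_2$ is integral, then $C=q_1\cap q_2\cap q_3$ by degree. Otherwise $C_0$ lies on a nondegenerate irreducible cubic surface, which is a smooth scroll or the cone over a twisted cubic. By B\'ezout's theorem this surface lies on every quadric through $C_0$. It is cut out by a net of quadrics, so it equals $q_1\cap q_2\cap q_3$ and contains $C$.

Leaving the complete intersections of genus five aside, we have attached a surface to each curve. Let $\Sigma$ be its minimal resolution and $\widetilde C$ the strict transform of $C$. Write $\se$ and $\fb$ for the negative section and the fiber of $\FF_k$. The possibilities are as follows.
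\[
\begin{array}{c|ccccc}
g&3&4&4&5&5\\\hline
\Sigma&\PP^2&\PP^1\times\PP^1&\FF_2&\FF_1&\FF_3\\
\widetilde C&\text{quartic}&(3,3)&3\se+6\fb\text{ or }2\se+6\fb&3\se+5\fb&2\se+8\fb\\
-K_\Sigma\cdot\widetilde C&12&12&12&13&14
\end{array}
\]
On $\FF_1$ the class is determined by degree and genus. On the cones it is determined by the degree and the fact that $\widetilde C\cdot\se\leq2$ is the multiplicity of $C$ at the vertex. We see that if $C$ passes through the vertex, it has a node there, so the vertex is never marked. A line has anticanonical degree $1$ or $2$. Hence $K_\Sigma|_{\widetilde C}+D$ has negative degree on each component, unless $(g,n)=(3,12)$.

The quadrics through $C$ form a vector bundle over the moduli stack, and the surfaces of one type form a single $\PGL_g$-orbit. So the stack $B$ of curves of one type has the Chow groups of an open subset of $[\,|\widetilde C|/G\,]$, where $G$ is the group of projective automorphisms of the surface. We treat the types in order of increasing dimension, using Lemma \ref{surface}. In all cases the hyperplane class at $p_i$ equals $\psi_i$ modulo $A^1(B)$.

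For $\PP^2$ there are no other generators, and on the cones $p_i^*\se=0$. On $\FF_1$ at most two markings lie on $\se$, so a nonzero monomial in the $p_i^*\se$ involves at most two indices. In these cases (a) applies. For the smooth quadric, apply the lemma to the identity component of $G$. The remaining generators are the differences $\epsilon_i$ of the two rulings at $p_i$, which are anti-invariant under the component group. The invariants are generated by $A^\bullet(B)$, the $\psi_i$, the $\epsilon_i\epsilon_j$, and the products of an $\epsilon_i$ with an anti-invariant class on the double cover of $B$. All of these come from open subsets of $\MM_{4,2}$, so they are tautological.

This completes genus four, and genus three for $n\leq11$.

\subsection{Twelve points on a quartic}
For $(g,n)=(3,12)$ the preceding argument applies outside the locus $W$ where $D\sim3K$, so we must discard $W$. On $W$, the divisor $D$ is the transverse intersection of $C$ with a unique cubic $T$.

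For $m\leq3$, the locus where a given set of $4m$ markings forms a divisor in $|mK|$ is the space of orderings over an open subset of $\PP(\pi_*\omega^m)$. It is therefore smooth over the stack of quartics, and it is a degeneracy locus of the expected codimension. So its class is tautological, and so is the class of an intersection of such loci for disjoint sets of markings. Stratify $W$ according to whether $T$ consists of three lines, consists of a line and a smooth conic, or is integral, and according to the distribution of the markings on the components. By (b), it suffices to prove that the invariant classes on each stratum are restrictions of tautological classes. We work modulo $\PGL_3$. The hyperplane classes $h_i$ of the points, and all classes coming from $U_{3,0}$, are tautological.

Suppose that $T$ is reducible, and single out one marking on a line of $T$. To construct a point of the stratum, we choose two other markings on each line, and the smooth conic if there is one. We then choose the remaining markings on these components, omitting the one singled out. Lastly we choose a quartic through these eleven points, which impose independent conditions by Lemma \ref{surface}. The twelfth point is a residual intersection. So the stratum is open in a tower of Severi--Brauer bundles over open sets. The hyperplane class of the space of conics is killed by removing the discriminant, and the other generators are tautological.

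Suppose that $T$ is integral, and use the transpositions $(9\,10)$ and $(11\,12)$. Let $P$ be the stack of integral cubics with distinct smooth points $p_1,\dots,p_8$. By Lemma \ref{surface}, $A^\bullet(P)$ is generated over $A^\bullet(B\PGL_3)$ by $h_1,\dots,h_8$ and the hyperplane class $h_T$ of the space of cubics. Let $P'\to P$ parametrize one more smooth point $r\in T$. The determinant of the evaluation of $H^0(\mathcal O_T(3))$ at the nine points vanishes exactly on nine sections of $P'\to P$: the sections $r=p_i$, and the section on which $p_1+\dots+p_8+r\in|\mathcal O_T(3)|$. Their complement is open in $[(\PP^2)^9/\PGL_3]$. Hence $A^\bullet(P')$ is generated by $A^\bullet(P)$, the class $h_r$ and the divisors $r=p_i$; the determinant expresses the ninth section in terms of these.

Map the stratum to $P'$ by taking for $r$ the third point of $T$ on the line $\overline{p_9p_{10}}$. Modulo the two transpositions, the stratum is open in a tower of projective bundles over $P'$. Indeed, one chooses $p_9+p_{10}$ in a pencil, then $p_{11}+p_{12}$ in the pencil $|\mathcal O_T(4)(-p_1-\dots-p_{10})|$, and then a quartic through $D$. The hyperplane classes of the pencils are not needed as generators, since their discriminants are removed. That of the quartics comes from $U_{3,0}$.

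It remains to see that the generators coming from $P'$ are tautological. The cubic has a simple zero at $p_1\in C$, which gives $h_T\equiv-4\psi_1$ modulo classes from $U_{3,0}$. On $\overline{p_9p_{10}}$ the cubic is a product of linear forms vanishing at $p_9$, $p_{10}$ and $r$, which expresses $h_r$ in terms of $h_9$, $h_{10}$ and $h_T$. The divisor $r=p_i$ is the zero locus of $p_i\wedge p_9\wedge p_{10}$, so its class is $h_i+h_9+h_{10}$. This completes genus three.

\subsection{Ten points on a net of quadrics}
Let $g=5$ and let $C$ be a complete intersection. The cokernel of the evaluation map $\Sym^2\mathbb E\to\bigoplus L_i^2$ is dual to $H^0(\omega_C^{-1}(D))$. If $C$ is irreducible, this line bundle has degree at most two, so it has at most one section up to scalars. If $C=C_0\cup L$, its sections vanish on $L$, and they are sections of a line bundle of degree $n-10$ on $C_0$.

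So there is at most one linear relation among the conditions imposed by the points on quadrics. Let $I$ be its support. Then $|I|\geq8$, and $|I|=10$ if $C$ is reducible. We cannot have $|I|=9$, since $p$ is a base point of $|K+p|$. Let $W_I$ be the locus with a given support. For $|I|=8$ it is the degeneracy locus of $\mathbb E\to\bigoplus_{i\in I}L_i$, of expected codimension $4$. Once these loci are removed, $W_I$ with $|I|=10$ is the degeneracy locus of $\pi_*\omega^2\to\bigoplus L_i^2$, of expected codimension $3$.

We use the classical description of self-associated points by isotropic subspaces; see \cite{ep}. Write $|I|=2k$, and let $V$ be the space of linear forms on $\PP^4$. There are vectors $v_i\in V^*$ over the $p_i$, for $i\in I$, with $\sum v_i^2=0$. They are unique up to signs and a common scalar. The resulting map $V\to\CC^I$ has isotropic image $\Lambda$ for the standard quadratic form. Its rank is $k$, since the points form a hyperplane section if $k=4$ and span $\PP^4$ if $k=5$.

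Conversely, choose a maximal isotropic subspace $\Lambda$, a surjection $V\to\Lambda$, and the points $p_j$ for $j\notin I$. On the open set where the points impose exactly $n-1$ conditions, choose a net of quadrics through them. This shows that, up to a finite gerbe, $W_I$ is the quotient by $\{\pm1\}^I$ of an open subset of a tower of vector and Grassmann bundles over open sets, with base $B\GL_5\times OG(k,2k)$.

A sign change exchanges the two components of $OG(k,2k)$, so $W_I$ is irreducible. Its dimension is $10+9$ for $k=5$, and $6-5+4(n-8)+3(13-n)=n+8$ for $k=4$. These are the expected values, so $[W_I]$ is tautological. The rational Chow ring of a component of $OG(k,2k)$ is generated by the Chern classes of $\Lambda$. Hence $A^\bullet(W_I)$ is generated by the Chern classes of $V$, of $\Lambda$ and of the net, and by the hyperplane classes of the $p_j$.

All of these are tautological. For $i\in I$, the vector $v_i$ trivializes $\mathcal O(1)$ at $p_i$, so $V=\mathbb E\otimes L_i^{-1}$. The net is a twist of $\ker(\Sym^2\mathbb E\to\pi_*\omega^2)$ by $L_i^{-2}$. If $k=5$, then $\Lambda=V$. If $k=4$, the differential vanishing on $I$ has a simple zero at $p_i$, so $\ker(V\to\Lambda)\cong L_i^2\otimes L_i^{-1}$. We may therefore discard all $W_I$, by (b).

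What is left is open in a Grassmann bundle over an open subset of $[(\PP^4)^n/\PGL_5]$. Its Chow ring is generated by the $\psi_i$ and classes from $U_{5,0}$. We have now established the first result announced in Section \ref{outline}.

\begin{thm}\label{aa}
Let $2\leq g\leq5$ and $g+n\leq15$. If $n\neq12$, every class on $U_{g,n}$ is old. If $n=12$, every class fixed by two disjoint transpositions is old. Moreover, every $\sym_3$-invariant class on $\M_{2,14}$ is old.
\end{thm}

\section{An Eisenstein series and its period}\label{eisenstein}

Let $f$ be the normalized cusp form of weight $18$ for $\SL_2(\Z)$. It is the product of the discriminant and the Eisenstein series of weight $6$, so $f(ir)>0$ for $r>1$. Its completed $L$-function is
\[ \Lambda(s)=\int_0^\infty f(ir)r^s\,\frac{dr}r=\int_1^\infty f(ir)(r^s-r^{18-s})\,\frac{dr}r. \]
Hence $\Lambda(9)=0$ and $\Lambda'(9)>0$. We use the first fact to construct a $\partial\db$-closed form on the seventh fibered power $\X^7$ of the universal abelian surface, and the second to show that it has a nonzero period.

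\subsection{The inducing form}
The stack $\X^7$ is a quotient of $\HH_2\times(\CC^2)^7$, with coordinates $\tau,z_1,\dots,z_7$. Write $z_k=x_k+\tau w_k$ with $x_k,w_k\in\RR^2$. The differentials of the entries of $x_k$ and $w_k$ form a flat frame of $\V$. In this way forms on $\A_2$ with values in $(\wedge^2\V)^{\otimes7}$ become forms on $\X^7$, compatibly with $\partial$ and $\db$. Put
\[ y=\im\tau,\qquad \delta=\sqrt{\det y},\qquad t=\frac{y_{12}+i\delta}{y_{11}},\qquad u_k=w_{k1}+tw_{k2}, \]
and define a form of type $(8,8)$ by
\[ \phi_s=f(t)\,\delta^s\;\partial t\wedge\db t\wedge\bigwedge_{k=1}^7\partial u_k\wedge\db u_k. \]

Let $P\subset\Sp_4$ be the Siegel parabolic. Its real unipotent radical fixes $\phi_s$. So do translations of the $z_k$ by periods, because of the factor $\partial t\wedge\db t$. We have $w_k^Tyw_k=y_{11}|u_k|^2$, so the subgroup $\SL_2(\RR)$ of the Levi factor acts by substitutions $(t,u_k)\mapsto(mt,u_k/(ct+d))$ with $m=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\RR)$. Such a substitution replaces $f$ by $f|_{18}m$ in $\phi_s$. A positive scalar matrix $A$ in the Levi factor multiplies $\phi_s$ by $(\det A)^{s-7}$.

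In $\phi_s$ we may replace $\partial u_k\wedge\db u_k$ by
\[ \varepsilon_k=(\partial w_{k1}+t\,\partial w_{k2})\wedge(\db w_{k1}+t\,\db w_{k2}). \]
Since $\partial w_k=\frac1{2i}y^{-1}(dx_k+\tau\,dw_k)$, this is a decomposable section of $\wedge^2\V_\CC$. It is Lagrangian, because $(1,t)$ is isotropic for $y^{-1}$. So $\varepsilon_1\wedge\dots\wedge\varepsilon_7$ lies in the orbit of a highest weight vector, and $\phi_s$ is a $2$-form with values in $\V_{7,7}$.

\begin{lem}\label{closed}
We have $\partial\db\phi_9=0$.
\end{lem}

\begin{proof}
Regard $t$ and the $u_k$ for a moment as independent variables, and put $h=y_{11}t-y_{12}$. The functions defined above solve the equations
\[ \ell_0:=y_{11}t^2-2y_{12}t+y_{22}=0,\qquad \ell_k:=t\im z_{k1}-\im z_{k2}-u_kh=0. \]
At this solution $h=i\delta$, and the Jacobian determinant with respect to $(t,u)$ is $J=2h(-h)^7$. Locally in $(\tau,z)$, consider the residue
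\[ \oint f(t)\,h\,\bigwedge_{j=0}^7\frac{\partial\ell_j\wedge\db\ell_j}{\ell_j}\;dt\,du_1\cdots du_7 \]
over a fixed small torus around the solution, where $\partial$ and $\db$ refer to $(\tau,z)$ only. For fixed $(t,u)$ the functions $h$ and $\ell_j$ are pluriharmonic. So each factor $\partial\ell_j\wedge\db\ell_j/\ell_j$ is both $\partial$- and $\db$-closed, and the residue is killed by $\partial\db$. On the other hand, the residue is a nonzero constant times $f(t)hJ^{-1}\bigwedge\partial\ell_j\wedge\db\ell_j$, evaluated at the solution. By implicit differentiation this equals $f(t)hJ\,\partial t\wedge\db t\wedge\bigwedge\partial u_k\wedge\db u_k$, and $hJ$ is a nonzero multiple of $\delta^9$.
\end{proof}

\subsection{The series}
Let $P^+\subset P(\Z)$ be the subgroup of index two with Levi factor $\SL_2(\Z)$, and put
\[ \E_s=\sum_{\gamma\in P^+\backslash\Sp_4(\Z)}\gamma^*\phi_s. \]
By the transformation rules above, the coefficients of $\E_s$ are Eisenstein series of level one, unitarily induced from $\pi_f\otimes|\det|^{s-17/2}$ on $P$. We use the following standard facts about such series \cite[I.2, II.1, IV.1]{mw}, \cite{kim}. They converge for $\mathrm{Re}\,s>10$ and continue meromorphically, with the same poles as their constant terms. The constant terms along the Klingen and Borel parabolics vanish. The constant term along $P$ is the sum of the inducing section and its image under the intertwining operator. That operator is the product of
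\[ \frac{L(f,s)\,\zeta(2s-17)}{L(f,s+1)\,\zeta(2s-16)} \]
and an archimedean operator which is holomorphic for $\mathrm{Re}\,s>17/2$.

Since $L(f,9)=0$ and $L(f,10)\neq0$, all these series are holomorphic at $s=9$, whatever the $K$-finite vector at infinity. Now $\partial\db$ is an invariant differential operator, so $\partial\db\E_s$ is the series induced from $\partial\db\phi_s$. Lemma \ref{closed} therefore gives $\partial\db\E_9=0$. We put
\[ \Phi=\mathrm{Re}\,\E_9. \]

An automorphic form with zero Klingen constant term decreases rapidly in the corresponding simple root \cite[I.2.10--I.2.12]{mw}. So on a Siegel set with $y_{11}\leq y_{22}$, each invariant derivative of $\Phi$ satisfies, for every $N$ and some $M$, the bound
\begin{equation}\label{decay} O(y_{11}^M\,y_{22}^{-N}). \end{equation}
The same holds for $\E_s$, locally uniformly in $s$ away from the poles.

\subsection{The period}
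Fix an elliptic curve $E_1$ with period $\tau_1$. On $E_1\times E_2$ consider the $1$-cycle $v=[E_1\times0]-[0\times E_2]$. As $E_2$ varies, $v^{\times7}$ sweeps out an $8$-cycle $Y$ on $\X^7$. The integral of $\E_s$ over $Y$ converges by \eqref{decay}, and is meromorphic in $s$.

\begin{prop}\label{period}
We have $\int_Y\Phi\neq0$.
\end{prop}

\begin{proof}
We unfold $\int_Y\E_s$ as in the doubling method \cite[Part A]{gpsr}. The cosets in the sum correspond to oriented rational Lagrangians in $\Q^2\oplus\Q^2$. Each Lagrangian is either a sum of two lines or a graph. The invariant norm of $\phi_s$ is a multiple of $|f(t)|(\im t)^9\delta^{\mathrm{Re}\,s-7}$, which is $O(\delta^{\mathrm{Re}\,s-7})$. So for $\mathrm{Re}\,s\gg0$ the contribution of the graphs converges absolutely, by comparison with the doubling integral of the constant function. For the sums of lines, absolute convergence will be clear from the computation.

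The second factor $\SL_2(\Z)$ acts freely on the graphs. So their contribution is a sum of integrals of $\langle\gamma^*\phi_s,v^{\otimes7}\rangle$ over the whole half plane $\{\tau_1\}\times\HH_1$. The stabilizer of a graph in $\SL_2(\RR)^2$ projects isomorphically to the first factor. Its elements fixing $\tau_1$ preserve both the half plane and $v$. After conjugation by $\gamma$ they lie in $P(\RR)$, and their Levi components form a maximal compact subgroup $K'\subset\SL_2(\RR)$. Hence the integral is unchanged when $f$ is replaced by $f|_{18}k$ with $k\in K'$. But $\int_{K'}f|_{18}k\,dk=0$, as one sees from the Taylor expansion of $f$ in the disc model centered at the fixed point of $K'$. So the graphs contribute nothing.

The oriented sums of lines form one orbit under $\SL_2(\Z)^2$. On $\tau=\mathrm{diag}(\tau_1,\tau_2)$, with $y_j=\im\tau_j$ and $\tau_1$ fixed, we have
\[ t=i\sqrt{y_2/y_1},\qquad\langle\varepsilon_k,v\rangle=-\frac i{y_1},\qquad\partial t\wedge\db t=\frac{i\,d\,\mathrm{Re}\,\tau_2\wedge dy_2}{8y_1y_2}. \]
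Substituting $y_2=y_1r^2$, we find that the integral of $\langle\phi_s,v^{\otimes7}\rangle$ over the strip $0\leq\mathrm{Re}\,\tau_2\leq1$ is $-\frac14y_1^{s-8}\Lambda(s)$. Summing over the first factor gives
\[ \int_Y\E_s=c\,\Lambda(s)\,E(\tau_1,s-8),\qquad c\in\Q^\times, \]
where $E(\tau,s)$ is the real analytic Eisenstein series for $\SL_2(\Z)$. It has residue $3/\pi$ at $s=1$. Thus $\int_Y\E_9=3c\Lambda'(9)/\pi$, which is real and nonzero.
\end{proof}

\section{Nonvanishing of a height}\label{height}

Let $X=\MM_{2,14}$, of dimension $17$, and let $p\colon X\to S=\A_2\sqcup\A_1\sqcup\A_0$ be the map to the Satake compactification. Let $\Delta\subset X$ be the divisor of curves with a nonseparating node. Put $X_0=p^{-1}(\A_0)$, the locus where all components are rational, and $X^\circ=X\setminus X_0$. The Abel--Jacobi images of the seven divisors $p_{2k-1}-p_{2k}$ define a proper map
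\[ a\colon X\setminus\Delta\to\X^7 \]
of degree $2^7$. We write $\Phi$ also for $a^*\Phi$. It is invariant under $\sym_2\wr\sym_7$.

We shall show that $\Phi$ is equivalent to a Green form for a real cycle on $X_0$. Proposition \ref{period} then becomes the statement that a height pairing is nonzero.

\subsection{The Deligne class of $\Phi$}
Blow up strata inside $X_0$ until the preimage of $\Delta$ is a normal crossing divisor $D_0\cup D_1$, where $D_0$ is the preimage of $X_0$. Let $q_j$ be local equations for the branches through a point. For $\nu=0,1$ put $\lambda_\nu=1+\sum|\log|q_j||$, the sum being over the branches of $D_\nu$.

Locally, $\tau$ and the $z_k$ are sums of a holomorphic function and a linear function of the $\log q_j$. The coefficient matrices in $\tau$ of the branches of $D_1$ have rank one and a common kernel, since these branches meet generically outside $D_0$. So the smaller successive minimum of $y$ is $O(\lambda_0)$, and the larger is at least a constant times $\lambda_1$. The entries of $y$, $y^{-1}$ and $w_k$, and all their derivatives along logarithmic vector fields, grow at most polynomially in $\lambda_0$ and $\lambda_1$. By \eqref{decay}, each coefficient of $\Phi$ in a logarithmic frame, and each of its logarithmic derivatives, is therefore
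\begin{equation}\label{mixed} O(\lambda_0^M\lambda_1^{-N}) \end{equation}
for every $N$ and some $M$.

In particular, $\Phi$ is a mixed form in the sense of Burgos, Kramer and K\"uhn: it has log growth along $D_0$ and log-log growth along $D_1$, to all orders. They prove that the inclusion of $\Omega^\bullet(\log D_0)$ in the complex of mixed forms is a filtered quasi-isomorphism for the Hodge filtration \cite[Theorem 2.42]{bkk}. The statement is local, so it holds on orbifolds. As $\Phi$ is real and $\partial\db$-closed, it defines a class in real Deligne--Beilinson cohomology (see \cite{burgos})
\[ [\Phi]\in H^{17}_\D(X^\circ,\RR(9)). \]
Its image in $H^{17}(X^\circ,\RR)$ is, up to a constant, the class of $\eta=d^c\Phi$.

A compact $8$-cycle $Z$ in $X^\circ$ defines a linear form $\langle\,\cdot\,,Z\rangle$ on $H^{17}_\D(X^\circ,\RR(9))$, by integration of smooth representatives.

\begin{lem}\label{pairing}
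We have $\langle[\Phi],Z\rangle=\int_{Z\setminus\Delta}\Phi$.
\end{lem}

\begin{proof}
Choose a Green form $g$ of logarithmic type for $Z$ \cite{gs}, cut off so as to have compact support in $X^\circ$. Put $\omega=dd^cg+\delta_Z$. Then $\langle[\Phi],Z\rangle=\int\Phi\wedge\omega$. Indeed, this holds for a smooth representative, and a smooth representative differs from $\Phi$ by currents in the images of $\partial$ and $\db$.

Let $\sigma$ be the canonical section of $\mathcal O(\Delta)$, with a smooth metric. Put $\chi_R=\chi(-\log\|\sigma\|/R)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The form $\chi_R\Phi$ is smooth on $X^\circ$, so
\[ \int\chi_R\Phi\wedge\omega-\int_Z\chi_R\Phi=\int dd^c(\chi_R\Phi)\wedge g. \]
The last integrand tends to zero pointwise as $R\to\infty$. On a log resolution of $|Z|\cup\Delta$ it is bounded, uniformly in $R$, by a volume form with logarithmic poles over $\Delta$, times a logarithm, times any negative power of $\lambda_1$; here we use \eqref{mixed}. Dominated convergence finishes the proof.
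\end{proof}

The locus $X_0$ is stratified by finite quotients of products of spaces $\M_{0,m}$. So $H^k_{X_0}(X)$ is of mixed Tate type, with weights at least $k$. By \cite{keel}, $W_{18}H^{18}_{X_0}(X)$ is spanned by the classes of $8$-dimensional strata in $X_0$.

\begin{lem}\label{weight}
The image of $[\eta]$ in $H^{18}_{X_0}(X,\RR)$ lies in $W_{18}$.
\end{lem}

\begin{proof}
Let $j\colon\A_2\to S\setminus\A_0$ be the inclusion, and put $H=H^3(S\setminus\A_0,j_!\V_{7,7})$. Pullback by $a$ gives a morphism of mixed Hodge structures $H\to H^{17}(X^\circ)$. The closed $\V_{7,7}$-valued form $\eta$ decreases rapidly along $\A_1$. Integrating it along the flow $\tau_{22}\mapsto\tau_{22}+ir$, $r\geq0$, gives a rapidly decreasing primitive near $\A_1$. After subtracting the differential of a cutoff of this primitive, $\eta$ vanishes near $\A_1$. So $[\eta]$ is the image of a class $\tilde\eta\in H$.

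Consider the exact sequence
\[ H^2(\A_1,\R j_*\V_{7,7})\to H\to H^3(\A_2,\V_{7,7}). \]
By Kostant's theorem and \cite{bw}, the restriction of $\R^1j_*\V_{7,7}$ to $\A_1$ is $\V_8$, and that of $\R^2j_*\V_{7,7}$ is a Tate twist of $\V_8$. So the first term is $H^1(\A_1,\V_8)$, of weights at most $18$. By \cite[VI.5.5]{fc}, the Hodge filtration of the last term jumps only at $0$, $8$, $9$ and $17$. Hence $\Q(-m)$ is not a subquotient of $H$ for $10\leq m\leq16$. As $H^{18}_{X_0}(X)$ is of Tate type, it suffices to prove that $\tilde\eta\in W_{33}H$. By the exact sequence, this amounts to $[\eta]\in W_{33}H^{17}(\X^7)$.

The quotient of weight $34$ is detected by integration over small tori around the point strata of a smooth toroidal compactification of $\X^7$, taken with level structure. The image in $\X^7$ of such a torus is homologous to a multiple of the torus on which $\im\tau$ and the $\im z_k$ are constant. The integral of $\eta$ over the latter does not depend on these constants. Taking $\im z_k=0$ and $y=\mathrm{diag}(1,R)$ with $R\to\infty$, we see from \eqref{decay} that it is zero.
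\end{proof}

If $Q$ is a homologically trivial $8$-cycle on $X_0$, it has a Green form $g_Q$ with logarithmic singularities and $dd^cg_Q+\delta_Q=0$. This form defines a class in $H^{17}_\D(X^\circ,\RR(9))$ whose boundary is the class of $Q$, up to a fixed constant \cite{burgos}.

\begin{prop}\label{green}
There are rational combinations $Q_j$ of strata in $X_0$, homologically trivial on $X$, and real numbers $c_j$, such that
\[ \int_{Z\setminus\Delta}\Phi=\sum_jc_j\int_Zg_{Q_j} \]
for every compact $8$-cycle $Z$ in $X^\circ$ that is homologically trivial on $X$.
\end{prop}

\begin{proof}
The mixed Tate structure $H^{17}_{X_0}(X)$ has weights at least $18$, so its complexification equals $F^9$. Therefore $H^{18}_{\D,X_0}(X,\RR(9))$ injects into Betti cohomology with supports in $X_0$. By Lemma \ref{weight}, the boundary of $[\Phi]$ is then a real combination of strata. It maps to zero in $H^{18}(X,\RR)$, so it is a real combination of cycles $Q_j$ as in the statement. By the localization sequence, $[\Phi]-\sum c_j[g_{Q_j}]$ comes from $H^{17}_\D(X,\RR(9))=H^{8,8}(X,\RR)$ for suitable $c_j$. Such a class pairs to zero with $Z$. Now apply Lemma \ref{pairing}.
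\end{proof}

\subsection{A test cycle}
Choose $E_1$ over $\Q$ with integral $j$-invariant, and let $e\in\A_1\subset S$ be its moduli point. Represent the refined pullback $a^!Y$ by a cycle over $\Q$ supported on $a^{-1}(|Y|)$, and let $Z_0$ be its closure in $X$. It lies over a complete curve $B\subset S$ that meets the boundary only in $e$. By the projection formula and Proposition \ref{period},
\[ \int_{Z_0\setminus\Delta}\Phi=2^7\int_Y\Phi\neq0. \]

\begin{lem}\label{correct}
The cycle $Z_0$ is homologous on $X$ to a cycle $Z_1$ that is defined over $\Q$ and supported on $p^{-1}(e)$.
\end{lem}

\begin{proof}
Let $\W=\Sym^7\V_{1,1}$. It is the sum of Tate twists of $\V_{m,m}$ for $m=1,3,5,7$. For these $m$ we have $W_{2+2m}H^2(\A_2,\V_{m,m})=0$, by the results on Eisenstein and inner cohomology in \cite[\S3]{pt}. The boundary of $S$ has codimension two, so the pure structure $IH^2(S,\W)$ injects into $H^2(\A_2,\W)$. Hence it vanishes, and by duality $IH^4(S,\W)=0$.

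The direct image of $\Q$ under $\X^7\to\A_2$ has $\W[-14]$ as a direct summand. The projector $\Pi_0$ onto it is a relative algebraic correspondence, built from multiplication maps, the polarization and permutations of the factors \cite{dm}. The class $v$ is primitive, and multiplication by an integer $r$ acts on it by $r^2$. So $\Pi_0$ fixes the class of $Y$ in cohomology with supports over $B$.

The closure of $2^{-7}a^*\Pi_0a_*$ in $X\times_SX$ defines an endomorphism of $\R p_*\Q$ \cite{ch}. Over $\A_2$ it is a projector with image $\W[-14]$. The endomorphism algebra is finite dimensional, so some polynomial in this endomorphism is a projector on all of $S$, with the same restriction to $\A_2$. By the decomposition theorem, its image is the sum of a shifted intersection complex of $\W$ and a complex supported on the boundary.

Take the class of $Z_0$ with supports over $B$, and subtract its component in this intersection complex. The difference vanishes over $\A_2$, so it comes from $H_{16}(p^{-1}(e))$. The subtracted component maps to zero in $H^{18}(X)$, since $IH^4(S,\W)=0$. Thus $[Z_0]$ comes from $H_{16}(p^{-1}(e))$.

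The fiber $p^{-1}(e)$ is the image of the Fulton--MacPherson space of $16$ points on $E_1$. By \cite[8.2.8]{hodge3} and semisimplicity, $[Z_0]$ is the image of a Hodge class on that space. Its motive is a sum of Tate twists of motives of powers of $E_1$, and on these all Hodge classes are algebraic. This gives a cycle $Z_1$ over $\overline\Q$, which we average over its Galois conjugates.
\end{proof}

\subsection{The height pairing}
Let $Z$ be the average of $Z_0-Z_1$ over $\sym_2\wr\sym_7$. It is homologically trivial, and $\int_{Z\setminus\Delta}\Phi\neq0$ because $Z_1$ lies in $\Delta$. By Proposition \ref{green}, there is a homologically trivial combination $Q$ of strata in $X_0$ with
\[ \int_Zg_Q\neq0. \]
Since $Z$ is invariant, we may average $Q$ and assume that it is invariant too.

The stack $X$ extends to a smooth proper stack over $\Z$. There the closures $\overline Q$ and $\overline Z$ are disjoint. Indeed, all curves in $\overline Q$ have only rational components. On the other hand, every curve in $Z$ has a component isomorphic to $E_1$, which has potentially good reduction at all primes. So in arithmetic intersection theory \cite{gs,gillet}, for any Green current $g_Z$,
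\[ \widehat{\deg}\bigl((\overline Q,g_Q)\cdot(\overline Z,g_Z)\bigr)=\frac12\int_Zg_Q\neq0. \]

Suppose that $Q=0$ in $A^9(X_\Q)$. Then $(\overline Q,g_Q)$ is equivalent to the sum of a cycle supported in finitely many closed fibers and a class $(0,h)$ with $h$ harmonic. The second summand pairs with $(\overline Z,g_Z)$ to give $\frac12\int_Zh=0$. The first also pairs to zero: by smooth proper base change, the reduction of $Z$ at each prime is homologically, hence numerically, trivial. This is a contradiction. Extension of scalars from $\Q$ to $\CC$ is injective on rational Chow groups, and so we have the second result announced in Section \ref{outline}.

\begin{thm}\label{bb}
There is a nonzero, homologically trivial, $\sym_2\wr\sym_7$-invariant class $Q\in R^9(\MM_{2,14})$.
\end{thm}

\end{document}
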